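\documentclass[11pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\d}{\partial}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{def1}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{Hill's equation in the Neumann spectrum and rigidity of convex drums}
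\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real analytic, strictly convex planar domain with an axis of symmetry is spectrally rigid for the Neumann and Robin Laplacians: each continuous isospectral deformation through smooth domains with that symmetry is trivial. The domain need not be close to a disk or an ellipse, and no genericity or nondegeneracy is assumed. The proof rests on a link with the Korteweg--de Vries hierarchy which requires neither symmetry nor analyticity. The coefficients in the expansion of whispering gallery eigenvalues are Laurent polynomials in a zero of $\Ai'$. We show that their highest poles are the KdV integrals of an explicit potential built from the curvature. Consequently, any isospectral deformation of an analytic, strictly convex drum induces an isospectral deformation of a Hill operator on its boundary.
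\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a planar domain bounded by a smooth simple closed curve. We study the eigenvalue problem
\begin{align}\label{bvp}
\begin{cases}
-\Delta u = \mu u, & \text{in } \Omega,\\
\d_\nu u + K u = 0, & \text{on } \d\Omega,
\end{cases}
\end{align}
where $\nu$ is the outward normal and $K$ is a smooth real function. The choice $K=0$ is the Neumann condition. Denote the set of eigenvalues by $\Spec(\Omega,K)$, and call $\Omega$ \emph{strictly convex} if its boundary curvature $\kappa$ is positive.

A \emph{deformation} is a family $(\Omega_t,K_t)$, $0\le t\le1$, in which $\d\Omega_t$ is the image of an embedding $\Gamma_t$ of the circle, and both $\Gamma_t$ and $K_t\circ\Gamma_t$ are continuous in $t$ for the $C^\infty$ topology. It is \emph{isospectral} if $\Spec(\Omega_t,K_t)$ does not depend on $t$. A conjecture of Sarnak \cite{Sar90} predicts that smooth planar domains admit no nontrivial isospectral deformations.

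\begin{theo}\label{main}
Let $\Omega_0$ be strictly convex, with real analytic boundary, and symmetric about a line. Fix a constant $K\in\R$. If $(\Omega_t,K)$ is an isospectral deformation through smooth domains which are symmetric about the same line, then each $\Omega_t$ is a translate of $\Omega_0$.
\end{theo}

The domains $\Omega_t$ with $t>0$ are not assumed to be analytic or convex. We deduce Theorem \ref{main} from the following result, in which there is no symmetry hypothesis.

\begin{theo}\label{kdv}
Let $(\Omega_t,K_t)$ be an isospectral deformation with $\Omega_0$ strictly convex. Then every $\Omega_t$ is strictly convex, and the numbers
\[
\ell,\qquad X,\qquad \HH_n[W]\quad (n\ge1)
\]
associated to $(\Omega_t,K_t)$ are independent of $t$, where
\begin{itemize}
\item $\ell$ is the perimeter and $s$ is arclength.
\item $x$ is the Lazutkin coordinate, $dx=\kappa^{2/3}ds$, and $X=\int\kappa^{2/3}ds$ is its period.
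\item $W$ is the $X$-periodic function
\begin{align}\label{W}
W=\frac1{10}\left(\frac{v''}{v}+2v^2\right)-\frac Kv,\qquad v=\kappa^{1/3},\qquad {}'=\frac d{dx}.
\end{align}
\item $\HH_n[W]=\int_0^Xr_n\,dx$ are the KdV integrals of $W$, given by
\begin{align}\label{rn}
r_1=-W,\qquad r_{n+1}=r_n'+\sum_{j=1}^{n-1}r_jr_{n-j}.
\end{align}
The first ones are $\HH_1=-\int W$, $\HH_3=\int W^2$ and $\HH_5=-\int(W'^2+2W^3)$. Those of even index vanish.
\end{itemize}
If in addition $\d\Omega_0$ and $K_0$ are real analytic, then the Hill operators
\[
-\frac{d^2}{dx^2}+W_t
\]
all have the same discriminant. In particular they have the same periodic and antiperiodic eigenvalues.
\end{theo}

Isospectral sets of Hill operators are tori \cite{MT76}, on which the even potentials form a totally disconnected subset. This is how symmetry enters Theorem \ref{main}. We also obtain the following.

\begin{coro}\label{cor}
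Let $(\Omega_t,K_t)$ be an isospectral deformation, with $\Omega_0$ strictly convex and with $\d\Omega_0$ and $K_0$ real analytic.
\begin{enumerate}
\item If $K_t$ is a fixed constant, then every $\d\Omega_t$ is real analytic. In particular, $\Omega_t=\Omega_0$ as soon as the two boundaries share an arc.
\item If $\Omega_t=\Omega_0$ for all $t$, and the domain and all the $K_t$ are symmetric about one line, then $K_t=K_0$.
\item If $K_t=0$ and $\Omega_0$ is an ellipse, then every $\Omega_t$ is congruent to $\Omega_0$.
\end{enumerate}
\end{coro}

The starting point is an idea of Kaloshin, Koval and Vig \cite{KKV24}. Wave invariants are too complicated to compute in full, but they become explicit if one keeps only their most singular part as an orbit degenerates. We apply this principle at the boundary itself, where the nearly degenerate orbits of rotation number $1/q$ accumulate, and we work with quasimodes instead of the trace. The role of the degeneracy parameter is played by a zero $-a$ of $\Ai'$. This number is never small. However, there are infinitely many such zeros and each invariant is a Laurent polynomial in $a$, so its highest pole at $a=0$ is again an invariant. These poles assemble into the KdV hierarchy.

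Our results do not settle Sarnak's conjecture in general. They do not cover the Dirichlet condition, for which the poles are absent. They also concern deformations, not isolated isospectral pairs.

\section{Background}

Earlier rigidity theorems for planar domains assume either proximity to an integrable table or a nondegeneracy condition. De Simoi, Kaloshin and Wei \cite{DKW17} proved length spectral rigidity for axially symmetric domains close to the disk. Hezari \cite{Hez17} treated Robin functions in that setting. Hezari and Zelditch \cite{HZ22} passed to the Laplace spectrum and showed that nearly circular ellipses are spectrally determined. For ellipses of arbitrary eccentricity, see \cite{GM79,HZ12,Vig18}, where the perturbations have two axes of symmetry, and Koval's local theorem \cite{Kov21} for almost every ellipse. Popov and Topalov \cite{PT12,PT19} obtained rigidity for certain tables with two symmetries by means of quasimodes.

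The closest result to Theorem \ref{main} is due to Zelditch \cite{Zel09}. He showed that an analytic domain with one axis of symmetry is spectrally determined among such domains, provided that it has a symmetric bouncing ball orbit satisfying several generic conditions on its length, its Poincar\'e map and the jet of the boundary. His conclusion is stronger than rigidity, and he allows Dirichlet conditions and nonconvex domains. Theorem \ref{main} instead has no exceptional domains and allows smooth competitors. Conditions on lengths are a real obstacle for the wave trace, since orbits of equal length can cancel to any finite order \cite{KV24}. Quasimodes are not affected by such cancellations.

The classical invariants attached to the boundary were found by Marvizi and Melrose \cite{MM82}, and the first few are computed in \cite{Sor15}. Buhovsky and Kaloshin \cite{BK18} showed that they do not determine a smooth domain. For quasi-analytic properties of Mather's $\beta$-function in the analytic case, see \cite{FKT26}. Popov \cite{Pop94} proved that strict convexity persists along deformations which preserve the length spectrum.

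Several of our tools are classical. Whispering gallery quasimodes are constructed in \cite{BB91,Laz93}, and the ansatz of Section \ref{red} is that of Langer and Olver \cite{Olv54}. The continuity argument of Section \ref{inv} is the one used in \cite{PT12}. Section \ref{mom} uses the quasimomentum of Marchenko and Ostrovskii \cite{MO75}. The new points are the identification in Proposition \ref{pole} and its use in the inverse problem.

\section{Billiard tables}

\subsection{Parametrization and notation}
Let $\Omega\subset\C$ be strictly convex, with its boundary oriented counterclockwise. Besides $s$ and $x$, we use the tangent angle $\phi$ and the affine arclength $\tau$. They are related by
\[
d\tau=v\,ds,\qquad dx=v\,d\tau,\qquad d\phi=v\,dx.
\]
The boundary parametrization $\gamma(\tau)$ satisfies $\gamma_\tau=v^{-1}e^{i\phi}$. The function $v(x)$ determines $\Omega$ up to a rigid motion, and
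\begin{align}\label{ints}
\int_0^Xv\,dx=2\pi,\qquad\int_0^Xv^{-2}dx=\ell.
\end{align}
Put
\begin{align}\label{A}
A=\frac{v''}v+2v^2=\frac12\left(\d_\phi^2+4\right)\kappa^{2/3},\qquad\text{so that}\qquad W=\frac A{10}-\frac Kv.
\end{align}

\begin{lemm}\label{lower}
The minimum of $\kappa$ has a positive lower bound which depends only on $\ell$, $X$, $\int W dx$ and an upper bound for $|K|$.
\end{lemm}

\begin{proof}
Let $w=\log v$, so that $v''/v=w''+w'^2$. By \eqref{ints} and the Cauchy--Schwarz inequality,
\[
\int w'^2dx\le\int A\,dx\le10\int W dx+10\sup|K|\sqrt{X\ell}.
\]
This bounds the oscillation of $w$. Finally, $\max v\ge2\pi/X$ by \eqref{ints}.
\end{proof}

\subsection{A conformal collar}
For a large integer $N$, define
\begin{align}\label{collar}
G(\tau,y)=\sum_{j=0}^{N+3}\frac{(iy)^j}{j!}\d_\tau^j\gamma(\tau).
\end{align}
For small $y\ge0$, these are coordinates on a collar inside $\Omega$. Since $G_y-iG_\tau=O(y^{N+3})$, the Laplacian equals $\Lambda^{-1}(\d_\tau^2+\d_y^2)$ up to an operator whose coefficients are $O(y^{N+2})$. Here $\Lambda=|G_\tau|^2$. Each Taylor coefficient $\Lambda_j$ of $\Lambda$ at $y=0$ is independent of $N$ once $N$ is large.

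\begin{lemm}\label{Lam}
We have $\Lambda=v^{-2}-2y+Ay^2+O(y^3)$. The boundary condition in \eqref{bvp} reads $u_y=(K/v)u$ at $y=0$.
\end{lemm}

\begin{proof}
As $\log\gamma_\tau=-w+i\phi$, Taylor expansion at $\tau+iy$ gives
\[
\log\Lambda=-2w-2y\phi_\tau+y^2w_{\tau\tau}+O(y^3).
\]
Substitute $\phi_\tau=v^2$ and $w_{\tau\tau}=vv''$, and exponentiate. At $y=0$, the vector $G_y=i\gamma_\tau$ is an inward normal of length $1/v$.
\end{proof}

\section{Whispering gallery invariants}\label{formal}

All series in this section are formal.

\subsection{The boundary layer equation}
We look for solutions of $(\Delta+k^2)U=0$ of the form
\begin{align}\label{ansatz}
U=v^{1/2}e^{iks}\psi(x,z),\qquad z=\frac{2y}{\eps^2},\qquad\eps=\left(\frac2k\right)^{1/3}.
\end{align}
Using $s_\tau=1/v$ and $\d_\tau=v\d_x$, one finds
\[
U_{\tau\tau}+k^2v^{-2}U=v^{1/2}e^{iks}\left(2ik\psi_x+v^{-1/2}(v\d_x)^2v^{1/2}\psi\right).
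\]
Set $T=i\eps\d_x$ and multiply the equation $U_{\tau\tau}+U_{yy}+k^2\Lambda U=0$ by $\eps^4/4$. By Lemma \ref{Lam}, the boundary value problem becomes
\begin{align}\label{layer}
\psi_{zz}=(z-T+\eps^2R)\psi,\qquad\psi_z=\frac{\eps^2K}{2v}\psi\quad\text{at }z=0,
\end{align}
where
\[
R=\frac14v^{-1/2}(vT)^2v^{1/2}-\sum_{j\ge2}2^{-j}\eps^{2j-4}\Lambda_jz^j.
\]

\begin{def1}
Let $\mathcal A$ be the algebra of series $P=\sum_{j\ge0}\eps^jP_j(x,z,T)$, in which each $P_j$ is a polynomial in $z$ and $T$ with smooth $X$-periodic coefficients. Powers of $T$ are written on the right, $z$ commutes with $T$, and $Tf=fT+i\eps f'$ for functions $f(x)$.
\end{def1}

Thus $R\in\mathcal A$, with leading term $R_0=\frac14(v^2T^2-Az^2)$.

\subsection{Reduction to the boundary}\label{red}
We next remove $R$ from the equation, at the cost of changing the boundary condition.

\begin{prop}\label{normal}
There exist $P,Q,B\in\mathcal A$ with the following property. If
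\begin{align}\label{model}
\Phi_{zz}=(z-T)\Phi,\qquad\Phi_z+\eps^2B\Phi=0\quad\text{at }z=0,
\end{align}
then $\psi=P\Phi+Q\Phi_z$ solves \eqref{layer}. Moreover $P=1+O(\eps^2)$, $Q=O(\eps^2)$, $B$ is independent of $z$, and
\begin{align}\label{B0}
B_0(x,T)=\frac W2+\left(\frac{2A}{15}-\frac{v^2}4\right)T^3.
\end{align}
\end{prop}

\begin{proof}
Write $Z=z-T$. If $\Phi_{zz}=Z\Phi$ and $\psi=P\Phi+Q\Phi_z$, then
\begin{align*}
\psi_z&=(P_z+QZ)\Phi+(P+Q_z)\Phi_z,\\
\psi_{zz}&=(P_{zz}+2Q_zZ+Q+PZ)\Phi+(2P_z+Q_{zz}+QZ)\Phi_z.
\end{align*}
Since $PZ-ZP=i\eps P_x$, and likewise for $Q$, the differential equation in \eqref{layer} follows from
\begin{align*}
P_{zz}+2Q_zZ+Q&=\eps^2RP-i\eps P_x,\\
2P_z+Q_{zz}&=\eps^2RQ-i\eps Q_x.
\end{align*}
Take $P_0=1$ and $Q_0=P_1=Q_1=0$. At order $\eps^j$, $j\ge2$, the right hand sides are known polynomials $F_j$ and $G_j$. Right multiplication by $Z$ is ordinary multiplication of polynomials. Eliminating $P_j$, we get
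\[
2Z\,\d_zQ_j+Q_j-\tfrac12\d_z^3Q_j=F_j-\tfrac12\d_zG_j.
\]
The operator on the left sends $Z^n$ to $(2n+1)Z^n$ plus a term of lower degree in $Z$. Hence there is a unique polynomial solution $Q_j$. The second equation then determines $P_j$, if we require $P_j=0$ at $z=0$.

For $j=2$ we have $G_2=0$ and $F_2=\frac14\left(v^2T^2-A(Z+T)^2\right)$. Therefore
\begin{align}\label{Q2}
Q_2=-\frac A{20}Z^2-\frac A6TZ+\frac{v^2-A}4T^2,\qquad P_2=\frac A{20}z.
\end{align}
The boundary condition in \eqref{layer} is $C\Phi+D\Phi_z=0$, with
\[
C=\left(P_z-QT-\frac{\eps^2K}{2v}P\right)\Big|_{z=0},\qquad D=\left(P+Q_z-\frac{\eps^2K}{2v}Q\right)\Big|_{z=0}.
\]
As $D=1+O(\eps^2)$ and $C=O(\eps^2)$, we may define $B\in\mathcal A$ by $\eps^2B=D^{-1}C$. At $z=0$, formula \eqref{Q2} gives $Q_2=(v^2/4-2A/15)T^2$, and \eqref{B0} follows.
\end{proof}

\subsection{Calculation of the highest pole}
Let $a>0$ satisfy $\Ai'(-a)=0$. Then $\Ai(-a)\ne0$. Define $\omega_j(a)$ by the Taylor expansion
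\[
\omega(\xi)=\frac{\Ai'(-a-\xi)}{\Ai(-a-\xi)}=\sum_{j\ge1}\omega_j(a)\xi^j.
\]
Airy's equation gives $d\omega/d\xi=a+\xi+\omega^2$. Consequently each $\omega_j$ is a universal polynomial in $a$, and
\begin{align}\label{om}
\omega_1=a,\qquad\omega_2=\tfrac12.
\end{align}

\begin{prop}\label{pole}
There are polynomials $\sigma_n(x,a)$ in $a$, $n\ge1$, with smooth $X$-periodic coefficients, such that the following hold. Put $J_n(a)=\int_0^X\sigma_n(x,a)\,dx$.
\begin{enumerate}
\item For every $a$ with $\Ai'(-a)=0$, problem \eqref{layer} has a solution
\begin{align}\label{sol}
\psi=e^{-i\vartheta x}\sum_{j\ge0}\eps^j\psi_j(x,z),\qquad\vartheta=\frac a\eps+\frac iX\sum_{n\ge1}\left(\frac\eps a\right)^nJ_n(a).
\end{align}
Each $\psi_j$ is a combination of $\Ai(z-a)$ and $\Ai'(z-a)$, whose coefficients are polynomial in $z$ and smooth and $X$-periodic in $x$. The leading term is $\psi_0=\Ai(z-a)/\Ai(-a)$.
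\item The values at $a=0$ are the KdV integrals:
\[
J_n(0)=(2i)^{-n}\HH_n[W].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Given a series $\eta$ in $\eps$ with coefficients in $C^\infty(\R)$, set
\[
\Phi=e^{-iax/\eps}\,\frac{\Ai(z-a-T)}{\Ai(-a-T)}\,\eta.
\]
The quotient is expanded in powers of $T$. This makes sense because each $T$ which falls on $\eta$ produces a factor $\eps$. Since $Te^{-iax/\eps}=e^{-iax/\eps}(a+T)$, the function $\Phi$ satisfies the differential equation in \eqref{model}. The boundary condition there becomes the scalar equation
\begin{align}\label{scalar}
\left(\omega(T)+\eps^2B(x,a+T)\right)\eta=0.
\end{align}

Put $\delta=\eps/a$ and look for
\[
\eta=\exp\int_0^x\sigma\,dx,\qquad\sigma=\sum_{n\ge1}\delta^n\sigma_n(x,a).
\]
Then $T^j\eta=(ia\delta)^jY_j\eta$, where $Y_j=(\d_x+\sigma)^j1$. We divide \eqref{scalar} by $a^2\delta\eta$ and examine the terms.
\begin{itemize}
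\item By \eqref{om}, the first two terms of $\omega(T)$ give $i\sigma-\frac\delta2(\sigma'+\sigma^2)$.
\item The term $\omega_jT^j$ with $j\ge3$ gives $i^j\omega_j(a)a^{j-2}\delta^{j-1}Y_j$, which is divisible by $a\delta$.
\item By \eqref{B0}, the term $\eps^2B_0(x,0)$ gives $\frac\delta2W$.
\item Every other term of $B(x,a+T)$ contains a factor $a$, $T$ or $\eps=a\delta$. Its contribution is therefore divisible by $a\delta$.
\end{itemize}
Thus \eqref{scalar} is equivalent to
\begin{align}\label{ric}
2i\sigma=\delta\left(\sigma'+\sigma^2-W+a\mathcal E\right).
\end{align}
Here $\mathcal E$ is a power series in $\delta$ whose coefficients are polynomials in $a$ and finitely many $Y_j$, with smooth periodic coefficients.

Because of the factor $\delta$ on the right, \eqref{ric} determines the $\sigma_n$ recursively, and each is a polynomial in $a$. At $a=0$ the recursion is
\[
2i\sigma_1=-W,\qquad2i\sigma_{n+1}=\sigma_n'+\sum_{j=1}^{n-1}\sigma_j\sigma_{n-j}.
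\]
Comparing with \eqref{rn}, we get $\sigma_n(x,0)=(2i)^{-n}r_n(x)$. This proves (2).

For (1), note that $e^{-iax/\eps}\eta$ is the product of $e^{-i\vartheta x}$ and a periodic series with leading term $1$. The operators used to pass from $\eta$ to $\psi=P\Phi+Q\Phi_z$ have periodic coefficients. Higher derivatives of $\Ai$ reduce to $\Ai$ and $\Ai'$ by Airy's equation.
\end{proof}

\begin{def1}
The \emph{truncated phase} associated to $a$ is
\begin{align}\label{Theta}
\Theta_N(k)=k\ell-\frac{aX}\eps-i\sum_{n=1}^N\left(\frac\eps a\right)^nJ_n(a),\qquad\eps=(2/k)^{1/3}.
\end{align}
We use the principal branch of the cube root.
\end{def1}

\begin{rema}
Equation \eqref{scalar} gives $\sigma_1=iB_0(x,a)$. The coefficient of $a^3$ in $J_1$ is then a multiple of $\int(v^2+8w'^2)dx$, which is a Marvizi--Melrose invariant. For the unit disk with $K=0$, we have $v=1$ and $A=2$, and the equation $\Theta_N(k)=2\pi m$ yields
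\[
k=m+a\left(\frac m2\right)^{1/3}+2^{1/3}\left(\frac{3a^2}{20}-\frac1{10a}\right)m^{-1/3}+\cdots.
\]
For the first zero $a=1.01879\ldots$, the last coefficient is $0.07249\ldots$. This agrees with Olver's expansion \cite{Olv54} for the first zero of the derivative of the Bessel function of order $m$. The term $-1/(10a)$ is the trace left by $W$.
\end{rema}

\section{Perturbation theory}

In this section $(\Omega_t,K_t)$, $t\in I$, is a deformation over a compact interval, and every $\Omega_t$ is strictly convex. We fix $a$ with $\Ai'(-a)=0$. The coefficients in Section \ref{formal} are obtained from $v$ and $K$ by finitely many algebraic operations, differentiations and integrations. They are therefore continuous in $t$, and all constants below are uniform on $I$.

\subsection{Quasimodes}
We allow $k$ to be complex, which spares us from proving that $\Theta_N$ is real.

\begin{prop}\label{quasi}
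Fix $N$. For all large $m\in\N$, the equation $\Theta_{N,t}(k)=2\pi m$ has a unique solution $k_m(t)$ with $|k-2\pi m/\ell_t|\le m^{1/2}$. This solution is continuous in $t$, and
\[
\dist\left(k_m(t)^2,\Spec(\Omega_t,K_t)\right)\le Cm^{-(N-8)/3}.
\]
\end{prop}

\begin{proof}
On the disk in question, $\Theta_N(k)-k\ell$ is $O(m^{1/3})$ and its derivative is $O(m^{-2/3})$. The contraction principle gives existence, uniqueness and continuity. Taking imaginary parts in \eqref{Theta}, we find
\[
\left(\ell+O(m^{-2/3})\right)\Im k_m=O(m^{-1/3}).
\]
In particular $\Im k_m\to0$ and $\arg\eps\to0$.

Let $k=k_m$, and let $\vartheta_N$ be the series $\vartheta$ in \eqref{sol} truncated at $n=N$. Choose a cutoff $\chi(y)$ which equals $1$ near $0$ and is supported in the collar \eqref{collar}. Define
\[
U=\chi(y)\,v^{1/2}e^{iks-i\vartheta_Nx}\sum_{j=0}^N\eps^j\psi_j\left(x,\frac{2y}{\eps^2}\right).
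\]
Since $k\ell-\vartheta_NX=\Theta_N(k)=2\pi m$, this is a single valued smooth function on $\overline\Omega$. The exponential factor has modulus $1+o(1)$. Along the ray $z=2y/\eps^2$, $y\ge0$, the functions $\psi_j$ and their derivatives are $O(e^{-|z|})$. Hence $\|U\|_{L^2}\ge c|\eps|$.

By Proposition \ref{pole}, the truncated series satisfies both equations in \eqref{layer} up to $O(|\eps|^{N+1}e^{-|z|/2})$, and the same holds for derivatives of the errors in $x$. The failure of \eqref{collar} to be conformal contributes $O(|k|^2|\eps|^{2N+4})$ to $\Delta U$, and the cutoff contributes an exponentially small term. Undoing the scaling, we obtain
\[
(\Delta+k^2)U=O(|\eps|^{N-3}),\qquad g:=\left(U_y-\frac KvU\right)\Big|_{y=0}=O(|\eps|^{N-1}).
\]
Each $\tau$ derivative of $g$ costs a factor $|k|=2|\eps|^{-3}$.

The function $\widetilde U=U-y\chi(y)g(\tau)$ satisfies the boundary condition exactly, and
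\[
\|(\Delta+k^2)\widetilde U\|_{L^2}\le C|\eps|^{N-7}.
\]
We may assume $N\geq 8$, since the assertion weakens as $N$ decreases only through the error term and we use it only for large $N$. Then $\|\widetilde U\|_{L^2}\ge c|\eps|/2$. The Robin Laplacian is self-adjoint and $|\eps|\asymp m^{-1/3}$, so the spectral theorem gives the claim. For $N<8$, the claim follows from the case $N=8$, because the two solutions differ by $O(m^{-(N+1)/3})$, so that their squares differ by $O(m^{(2-N)/3})$.
\end{proof}

\subsection{Invariance}\label{inv}

\begin{prop}\label{invariance}
If the deformation is isospectral, then $\ell$, $X$ and all $\HH_n[W]$ are constant on $I$.
\end{prop}

\begin{proof}
Let $M\ge2$ be an integer and take $N=3M+8$. By Proposition \ref{quasi}, the continuous path $t\mapsto k_m(t)^2$ lies in a union of disks of radius $Cm^{-M}$. These disks are centered at points of the common spectrum of size $O(m^2)$. By Weyl's law there are $O(m^2)$ such points. A connected subset of the union thus has diameter $O(m^{2-M})$. It follows that
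\[
k_m(t)-k_m(t')=O(m^{1-M}),\qquad t,t'\in I.
\]
We have $\Theta_{N,t}(k_m(t))=2\pi m=\Theta_{N,t'}(k_m(t'))$, and the derivative of $\Theta_{N,t}$ is bounded. Hence
\[
\Theta_{N,t}(k_m(t'))-\Theta_{N,t'}(k_m(t'))=O(m^{1-M}).
\]
The left hand side is a Laurent polynomial in $\eps$, with coefficients independent of $m$, evaluated at points with $|\eps|\asymp m^{-1/3}$. Its coefficients of degree less than $3(M-1)$ must vanish.

As $M$ is arbitrary, \eqref{Theta} shows that $\ell$, $X$ and every $J_n(a)$ are independent of $t$. This holds for each of the infinitely many $a$ with $\Ai'(-a)=0$. Since $J_n$ is a polynomial, $J_n(0)$ is also independent of $t$. Proposition \ref{pole}(2) finishes the proof.
\end{proof}

\section{Hill's equation and rigidity}

\subsection{A moment problem}\label{mom}
For a smooth real $X$-periodic potential $W$, the \emph{discriminant} $\mathcal D_W(\lambda)$ is the trace of the monodromy matrix of $-f''+Wf=\lambda f$ over one period. The spectrum on $\R$ is the set where $\mathcal D_W\in[-2,2]$. The periodic and antiperiodic eigenvalues are the roots of $\mathcal D_W=\pm2$.

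\begin{def1}
We call $W$ \emph{determinate} if, for every $c\in\N$,
\[
\sum_{j\ge1}\left|\HH_{2j+1}[W+c]\right|^{-1/(2j)}=\infty.
\]
\end{def1}

\begin{lemm}\label{analytic}
Real analytic potentials are determinate.
\end{lemm}

\begin{proof}
It suffices to prove $|\HH_n[W]|\le C^nn!$ for every analytic $W$. Suppose that $W$ is holomorphic and bounded by $C\ge4$ in a strip $|\Im x|<\rho\le1$. Let $d=\rho-|\Im x|$. We claim that
\[
|r_n|\le C^n(n-1)!\,d^{1-n}.
\]
This is true for $n=1$. If it holds up to $n$, Cauchy's estimate on a disk of radius $d/n$ gives $|r_n'|\le eC^nn!\,d^{-n}$. The sum in \eqref{rn} is at most $C^nn!\,d^{-n}$. As $e+1<C$, the claim follows for $n+1$.
\end{proof}

\begin{prop}\label{moment}
Let $W$ and $\widetilde W$ be smooth, real and $X$-periodic, with $\HH_n[W]=\HH_n[\widetilde W]$ for all $n$. If $W$ is determinate, then $\mathcal D_W=\mathcal D_{\widetilde W}$.
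\end{prop}

\begin{proof}
For a smooth periodic potential $V$ and large $y>0$, let $\varrho_V(y)\in(0,1)$ be the smaller Floquet multiplier of $-f''+Vf=-y^2f$. The classical Riccati expansion \cite[Section 1.4]{Mar11} reads
\begin{align}\label{floq}
\log\varrho_V(y)\sim-Xy+\sum_{n\ge1}\frac{\HH_n[V]}{(2y)^n},\qquad y\to\infty.
\end{align}
Since $\varrho_{V+c}(y)=\varrho_V(\sqrt{y^2+c})$, the hypothesis on the KdV integrals is preserved when the same constant is added to both potentials. Choose $c\in\N$ so that $W+c$ and $\widetilde W+c$ are positive, and let $V$ be either of them.

For $\Im\zeta>0$, the number $\zeta^2$ lies outside $[0,\infty)$ and hence outside the spectrum of $-d^2/dx^2+V$. So exactly one Floquet multiplier at $\zeta^2$ has modulus less than $1$. Write it as $e^{iX\theta(\zeta)}$, with $\theta$ holomorphic and purely imaginary on the imaginary axis. Then $\theta$ maps the upper half plane to itself.

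By \eqref{floq}, $\theta(iy)/(iy)\to1$. The Herglotz representation then shows that $\theta(\zeta)-\zeta$ has nonnegative imaginary part. Along the imaginary axis, \eqref{floq} becomes
\[
\theta(\zeta)-\zeta\sim-\sum_{j\ge0}\frac{m_{2j}}{\zeta^{2j+1}},\qquad m_{2j}=\frac{(-1)^{j+1}\HH_{2j+1}[V]}{2^{2j+1}X}.
\]
By the Hamburger--Nevanlinna theorem \cite[Theorem 3.2.1]{Akh65}, a function with these two properties has the form
\[
\theta(\zeta)-\zeta=\int_\R\frac{d\mathfrak m(\xi)}{\xi-\zeta},
\]
where $\mathfrak m$ is a positive measure with even moments $m_{2j}$ and vanishing odd moments.

The two measures obtained from $W+c$ and $\widetilde W+c$ thus have the same moments. These satisfy Carleman's condition $\sum m_{2j}^{-1/(2j)}=\infty$, so the measures coincide \cite[Chapter 2]{Akh65}. Finally, $\mathcal D_V(\zeta^2)=2\cos X\theta(\zeta)$.
\end{proof}

\subsection{Even potentials}

\begin{lemm}\label{even}
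Let $W_t$, $0\le t\le1$, be a continuous family of smooth, even, $X$-periodic potentials with the same discriminant. Then $W_t=W_0$.
\end{lemm}

\begin{proof}
Consider $-d^2/dx^2+W_t$ on $[0,X/2]$, with the Dirichlet condition at $0$ and either the Dirichlet or the Neumann condition at $X/2$. By reflection, the eigenfunctions extend to periodic solutions in the first case and to antiperiodic solutions in the second. Each eigenvalue is continuous in $t$ and belongs to the fixed discrete set $\{\mathcal D_{W_0}=\pm2\}$, so it is constant. By Borg's theorem \cite{Bor46}, these two spectra determine the potential on $[0,X/2]$.
\end{proof}

To recover the curvature from $W$, we rewrite \eqref{W} as
\begin{align}\label{duff}
v''=10Wv+10K-2v^3.
\end{align}

\begin{lemm}\label{discrete}
Fix a smooth function $W$ and a constant $K$. For $p\in\R$, let $v_p$ solve \eqref{duff} with $v_p(0)=p$ and $v_p'(0)=0$. Then $v_p$ exists on $[0,X/2]$, and the set of $p$ with $v_p'(X/2)=0$ is discrete.
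\end{lemm}

\begin{proof}
Along a solution, the function $E=1+v'^2+v^4$ satisfies
\[
|E'|=20\,|v'(Wv+K)|\le CE^{3/4}.
\]
Thus $E^{1/4}$ varies by a bounded amount on $[0,X/2]$, and the solution exists there. The right hand side of \eqref{duff} is polynomial in $v$, so $F(p)=v_p'(X/2)$ is real analytic on $\R$. It remains to show that $F$ does not vanish identically.

As $p\to+\infty$, we have $v_p'^2+v_p^4=p^4(1+O(1/p))$ uniformly on $[0,X/2]$. Let $\alpha_p(x)$ be the continuous argument of $pv_p-iv_p'$ with $\alpha_p(0)=0$. For large $p$,
\[
\alpha_p'=p\,\frac{v_p'^2+2v_p^4-10Wv_p^2-10Kv_p}{p^2v_p^2+v_p'^2}\ge\frac p6.
\]
The number $\alpha_p(X/2)$ is continuous in $p$ and tends to infinity. It therefore takes values outside $\pi\Z$, and at such values $F(p)\ne0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{kdv}]
Suppose that some $\Omega_t$ is not strictly convex. Strict convexity is an open condition, so there is a first such time $t_*>0$. Apply Proposition \ref{invariance} on compact subintervals of $[0,t_*)$. It shows that $\ell$, $X$ and $\int W dx$ are constant on $[0,t_*)$. By Lemma \ref{lower}, the curvature has a uniform positive lower bound there. By continuity the same bound holds at $t_*$, which is a contradiction.

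Hence all $\Omega_t$ are strictly convex, and Proposition \ref{invariance} applies on $[0,1]$. If $\d\Omega_0$ and $K_0$ are analytic, then $W_0$ is an analytic function of $x$. Lemma \ref{analytic} and Proposition \ref{moment} give $\mathcal D_{W_t}=\mathcal D_{W_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the line of symmetry to be the real axis. By Theorem \ref{kdv}, each $\Omega_t$ is strictly convex and $X$ is constant. Place the origin of $x$ at the right hand point where $\d\Omega_t$ meets the axis. This point depends continuously on $t$. Then $v_t$ and $W_t$ are continuous families of even $X$-periodic functions.

Theorem \ref{kdv} and Lemma \ref{even} show that $W_t=W_0$. All the $v_t$ therefore solve the same equation \eqref{duff}, and they satisfy $v_t'(0)=v_t'(X/2)=0$. By Lemma \ref{discrete}, the continuous function $t\mapsto v_t(0)$ takes values in a discrete set. It is constant, and so $v_t=v_0$. The tangent at $x=0$ is vertical for every $t$. Hence $\Omega_t$ is a translate of $\Omega_0$.
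\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By Trubowitz's theorem \cite{Tru77}, a smooth periodic potential is real analytic if and only if its gap lengths decay exponentially. The gaps are determined by the discriminant, so every $W_t$ is analytic. Then $v_t$ is analytic by \eqref{duff}, and so is $\d\Omega_t$. Two analytic simple closed curves which share an arc coincide.

(2) Theorem \ref{kdv} and Lemma \ref{even} give $W_t=W_0$. Since $v$ is fixed, \eqref{W} gives $K_t=K_0$.

(3) An ellipse with semi-axes $b_1,b_2$ has
\[
\kappa^{2/3}=(b_1b_2)^{-4/3}\left(b_1^2\sin^2\phi+b_2^2\cos^2\phi\right).
\]
By \eqref{A}, the function $A$ is constant exactly when $\kappa^{2/3}=A/2+r\cos2(\phi-\phi_0)$ with $0\le r<A/2$. This happens exactly when the domain is an ellipse. So $W_0$ is constant, that is, $X\HH_3=\HH_1^2$. By Theorem \ref{kdv} and the equality case of the Cauchy--Schwarz inequality, $W_t$ is the same constant. Thus $\Omega_t$ is an ellipse with the same value of $A$. Its perimeter $\int(A/2+r\cos2\phi)^{-3/2}d\phi$ is strictly increasing in $r$, so $r$ is constant as well.
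\end{proof}

\begin{rema}
In the proof of Theorem \ref{main}, analyticity served only to make $W_0$ determinate. Each $\HH_n$ is continuous in the $C^\infty$ topology, so determinacy is a $G_\delta$ condition. Analytic symmetric domains are dense among smooth symmetric strictly convex ones, as one sees by truncating the Fourier series of the support function. Theorem \ref{main} therefore holds on a dense $G_\delta$ subset of the smooth class which contains every analytic domain.
\end{rema}

\section{Future directions}

Theorem \ref{kdv} confines any isospectral deformation of an analytic, strictly convex drum to an isospectral torus of Hill's equation. We have used only the constant terms of the polynomials $J_n(a)$, although all their coefficients are invariant. The following questions remain open:
\begin{itemize}
\item Do the other coefficients of $J_n$ prevent all motion on this torus other than translation in $x$? A positive answer would be the main step towards removing the symmetry from Theorem \ref{main}.
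\item Can the $J_n$ be read off from the Balian--Bloch invariants of the orbits of rotation number $1/q$, as $q\to\infty$? This would extend Theorem \ref{kdv} from deformations to isospectral pairs.
\item Is there a substitute for the Hill operator under the Dirichlet condition? There the analogue of $\omega_1$ is a nonzero constant, and the recursion produces no poles in $a$.
\end{itemize}

\end{document}
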